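\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{irthm}{Theorem (Ishii--Reguera)}
\newtheorem*{maintheorem}{Main Theorem}
\theoremstyle{remark}
\newtheorem*{remarks}{Remarks}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\PP}{\mathbb{P}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\Fr}{Fr}

\begin{document}
\title[Flops of curves via matrix factorization]{Flops of curves in every dimension via matrix factorization}
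\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

A flop is built from two small contractions $Y\to X\leftarrow Y^+$ on whose fibers the canonical class is trivial. Flops of complex threefolds are understood in great detail, and most of that understanding goes back to a theorem of Reid \cite{Reid}: when $Y$ is smooth, a general hyperplane section through a singular point of $X$ is a rational double point. In particular $X$ is a hypersurface of multiplicity two, and the flop is induced by its covering involution \cite{Kollar}. In higher dimension none of this holds in general, as the standard flop of a plane in a fivefold shows. This paper is about the flops, in arbitrary dimension, for which the fibers of $Y\to X$ are curves.

Curto and Morrison \cite{CM} proposed to describe a threefold flop by a matrix factorization of the equation of $X$. They conjectured that a flop of length $\ell$ comes from a pair of $2\ell\times2\ell$ matrices $xI\mp\Xi$, the two sides being the Grassmann blowups of the two cokernels, and they proved this for $\ell=1$ and $2$. Their conjectures were established for all lengths by Gustavsen and Ile \cite{GI}, who also allowed reducible exceptional curves. Karmazyn \cite{Karmazyn} obtained the universal matrices from noncommutative algebras. Smooth threefold flops have recently been classified by Brown and Wemyss \cite{BW}.

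The arguments of \cite{CM,GI,Karmazyn} all begin with the rational double point supplied by Reid's theorem. In higher dimension some substitute for that theorem has had to be assumed. Van den Bergh \cite{VdB} proves that a flop with one-dimensional fibers is a derived equivalence \emph{provided} that $X$ has hypersurface singularities of multiplicity two. The higher-dimensional form of Bridgeland's theorem in \cite[Theorem 1.3]{Chen} assumes a dimension bound on the other side of the flop. In positive characteristic, Tanaka \cite{Tanaka} has shown that flops of smooth threefolds are smooth.

We prove that no such assumption is needed. \emph{In every dimension and every characteristic, a crepant contraction of a smooth variety with one-dimensional fibers has compound Du Val singularities, and it is the Grassmann blowup of a matrix factorization of the shape predicted by Curto and Morrison.} If the contraction is small, then its flop exists, is smooth, and is obtained by switching the two factors. The lengths are at most $6$. The statement about matrix factorizations remains true when $Y$ has arbitrary hypersurface singularities at finitely many points of the fiber.

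The proof does not use Reid's theorem. It studies the scheme-theoretic fiber $C$, and has two parts. A linkage argument shows that $X$ is a double point as soon as $C$ is generically contained in a smooth surface. To see that $C$ has this property, we build it from the reduced curve one layer at a time and show that there is never a choice for the next layer. A choice would produce, after a deformation of $Y$, a sequence of thickenings whose Euler characteristics grow too slowly for the curve to be contractible. Growth estimates of this kind have been used to bound normal bundles of exceptional curves; see \cite[Lecture 16]{CKM} and Ando \cite{Ando}. The idea of handling a singular $Y$ through a smoothing is borrowed from Chen \cite{Chen}.

The paper is organized as follows. In section~\ref{sec:1} we construct the matrix factorization, assuming that $X$ is a double point. In section~\ref{sec:2} we recall the threefold picture and state the main theorem. Section~\ref{sec:3} proves a vanishing theorem valid in all characteristics, and section~\ref{sec:4} contains the linkage argument. Sections~\ref{sec:5} and~\ref{sec:6} treat an irreducible fiber in a smooth variety. The proof is completed in section~\ref{sec:7}.

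\section{Matrix factorizations and Grassmann blowups}\label{sec:1}

We work over an algebraically closed field $k$ of any characteristic. By Weierstrass preparation, a complete hypersurface ring of dimension $d$ and multiplicity two (a \emph{double point}) can be written as
\begin{equation}\label{eq:double}
R=\Lambda[x]/(F),\qquad \Lambda=k[[x_1,\dots,x_d]],\qquad F=x^2+bx+c,
\end{equation}
with $b,c\in\Lambda$. Outside characteristic $2$ we may take $b=0$. Let $\sigma$ be the automorphism $x\mapsto-x-b$ of $R$.

A \emph{matrix factorization} of $F$ is a pair of square matrices with $\Phi\Psi=\Psi\Phi=FI$. The two cokernels are maximal Cohen--Macaulay $R$-modules, and each is a syzygy of the other \cite{Eisenbud}. A quotient $M$ of $R^n$ of rank $\ell$ defines a rational map from $\Spec R$ to the Grassmannian of $\ell$-dimensional quotients of $k^n$. Following \cite{CM}, we call the closure of its graph the \emph{Grassmann blowup} of $M$. We do not normalize it.

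Let $(R,\fm)$ now be any complete normal local $k$-domain with residue field $k$ and dimension $d\ge2$. Let $f:Y\to\Spec R$ be projective and birational, with $Y$ normal. Write $C$ for the closed fiber and $\cI=\fm\cO_Y$ for its ideal. We call $f$ a \emph{curve contraction} if
\begin{itemize}
\item $C$ has dimension one;
\item $Y$ has at worst hypersurface singularities, and is regular at the generic points of $C$;
\item $\omega_Y$ has degree zero on each irreducible component $Z_i$ of $C_{\rm red}$.
\end{itemize}
The \emph{length} $\ell_i$ of $Z_i$ is the multiplicity of $C$ along it. We call $f$ \emph{acyclic} if $H^1(Y,\cO_Y)=0$.

Coherent sheaves on $Y$ have no $H^2$, so in the acyclic case globally generated sheaves have no $H^1$. Hence $H^0(\cO_C)=k$ and $H^1(\cO_C)=0$, the fiber has no embedded points, and each $Z_i$ is isomorphic to $\PP^1$. A line bundle on $Y$ is determined by its degrees on the $Z_i$, and these are arbitrary. It is globally generated if they are nonnegative, and very ample if they are positive; see \cite[Theorem 12.1]{Lipman} and \cite[\S3.4]{VdB}. In particular $\omega_Y\cong\cO_Y$. Grothendieck duality then shows that $R$ is Gorenstein, that $f$ is crepant, and that
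\begin{equation}\label{eq:duality}
\mathbf{R}\!\Hom_R(\mathbf{R}\Gamma(\cM),R)\cong\mathbf{R}\Gamma(\cM^*)
\end{equation}
for every vector bundle $\cM$ on $Y$.

The next theorem is the easy part of our result. It combines the bundles of Artin--Verdier \cite{AV} and Van den Bergh \cite{VdB} with the involution of \cite{Kollar}; compare \cite{GI}.

\begin{theorem}\label{thm:mf}
Let $f$ be an acyclic curve contraction with $R$ of the form \eqref{eq:double}. Let $L$ be an ample line bundle on $Y$, and put $\ell=\sum\ell_i\deg(L|_{Z_i})$. There is a $2\ell\times2\ell$ matrix $\Xi$, with entries in the maximal ideal of $\Lambda$, such that
\begin{equation}\label{eq:mf}
\Phi=xI_{2\ell}-\Xi,\qquad \Psi=(x+b)I_{2\ell}+\Xi
\end{equation}
is a matrix factorization of $F$ with the following properties. The modules $M=\coker\Phi$ and $M^+=\coker\Psi$ have rank $\ell$. The Grassmann blowup of $M$ is $f$, and that of $M^+$ is $\sigma\circ f$. If $f$ is small, then $\sigma\circ f$ is its flop.
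\end{theorem}

\begin{proof}
A nonzero section of $L^{-1}|_C$, multiplied by a suitable section of $L$, would be a nonzero constant. This is impossible since $\ell>0$. So $H^1(L^{-1})\otimes k=H^1(L^{-1}|_C)$ has dimension $\ell-1$. A minimal set of generators of $H^1(L^{-1})$ defines an extension
\[
0\to\cO_Y^{\ell-1}\to\cM\to L\to0
\]
in which $\cM$ is globally generated and $H^1(\cM^*)=0$. By \eqref{eq:duality}, $M=H^0(\cM)$ is maximal Cohen--Macaulay of rank $\ell$. It is therefore free of rank $2\ell$ over $\Lambda$.

Let $\Xi$ be the matrix of multiplication by $x$. Then $M=\coker\Phi$ and $\Xi^2+b\Xi+c=0$, so \eqref{eq:mf} is a matrix factorization. The module $M$ surjects onto $H^0(\cM|_C)$, which has dimension $2\ell$. Thus $M$ needs $2\ell$ generators, and no entry of $\Xi$ is a unit.

The surjection $\cO_Y^{2\ell}\to\cM$ maps $Y$ to the product of $\Spec R$ and a Grassmannian. The map $\bigwedge^\ell M\to H^0(L)$ is onto, as one sees by wedging with the $\ell-1$ given sections of $\cM$. Since $L$ is very ample, $Y$ is embedded as a closed integral subscheme. Hence it is the Grassmann blowup of $M$. From $\sigma(\Phi)=-\Psi$ we get $M^+=\sigma^*M$, whose Grassmann blowup is $\sigma\circ f$.

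For a Weil divisor $D$ on $\Spec R$, the sum $D+\sigma D$ is pulled back from $\Spec\Lambda$ and so is principal. If $f$ is small, the proper transform of $L^{-1}$ is therefore ample for $\sigma\circ f$. This is the defining property of the flop.
\end{proof}

\section{Hyperplane sections and flops}\label{sec:2}

When $C$ is irreducible and $L$ has degree one, the number $\ell$ in Theorem~\ref{thm:mf} is Koll\'ar's length \cite{CKM}. For complex threefolds the conclusion of the theorem is then the content of Conjectures 1 and 2 of \cite{CM}. Conjecture 3 is the same statement for the versal deformation of a partial resolution of a rational double point, where the base is visibly a double point. The problem in general is to show that $R$ has the form \eqref{eq:double}.

A singular point of a $d$-dimensional variety is \emph{compound Du Val} if $d-2$ functions cut it down to a rational double point. The same then holds for $d-2$ general elements of $\fm$, and we call the result the \emph{general surface section}. (General elements are taken from a sufficiently large finite-dimensional space of generators of $\fm$.) For flops of smooth complex threefolds with irreducible center, Katz and Morrison \cite{KM} showed that the length determines the type of this section; Kawamata \cite{Kawamata} gave a second proof.

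Once $X$ is known to be a hypersurface, compound Du Val points can be recognized by their discrepancies. We use the following case of \cite[Theorem 4.8]{IR}, which holds in every characteristic.

\begin{irthm}
A singular closed point of a normal $d$-dimensional variety with hypersurface singularities is compound Du Val if and only if every divisor centered at that point has log discrepancy at least $d-1$.
\end{irthm}

\begin{maintheorem}
Let $f:Y\to X$ be a projective birational morphism of normal varieties of any dimension over $k$. Let $o\in X$ be a closed point whose fiber $C$ has dimension one. Assume that $Y$ has at worst hypersurface singularities along $C$, that $Y$ is smooth at the generic points of $C$, and that $K_Y$ has degree zero on every component of $C$.
\begin{enumerate}
\item[(a)] The sheaf $R^1f_*\cO_Y$ vanishes near $o$, and $X$ has a hypersurface double point at $o$.
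\item[(b)] Over $\widehat{\cO}_{X,o}$ all the conclusions of Theorem~\ref{thm:mf} hold. In particular, if $f$ is small, then its flop exists near $o$, and the two sides are the Grassmann blowups of the cokernels of the matrices \eqref{eq:mf}.
\item[(c)] If $Y$ is smooth or compound Du Val at each closed point of $C$, then $X$ is compound Du Val at $o$. The inverse image of the general surface section is a partial resolution dominated by the minimal resolution. The lengths $\ell_i$ are the corresponding coefficients of the highest root, so $\ell_i\le6$.
\item[(d)] Suppose that $Y$ is smooth and that $C$ is irreducible of length $\ell$. If $\ell=3$, suppose that the characteristic is not $2$. Then the general surface section has type $A_1$, $D_4$, $E_6$, $E_7$, $E_8$, $E_8$ for $\ell=1,\dots,6$, respectively.
\end{enumerate}
\end{maintheorem}

\begin{remarks}\quad
\begin{enumerate}
\item By (b), the formal neighborhoods of the fibers in $Y$ and in the flop $Y^+$ are isomorphic. So the flop of a smooth variety along one-dimensional fibers is smooth and again has one-dimensional fibers. In characteristic zero, (a) supplies the hypothesis on $X$ in \cite[Theorem C]{VdB}. Every such flop of a smooth quasi-projective variety, over a quasi-projective base, is therefore a derived equivalence.
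\item In (c), $Y$ is formally a flat deformation of the partial resolution. In characteristic zero, (d) and versality show that the six universal flops of \cite{GI,Karmazyn} are universal in every dimension.
\item Part (a) fails if the fiber has dimension two. The total space of $\cO_{\PP^2}(-1)^3$ contracts to a fivefold of embedding dimension $9$.
\item Hypersurface singularities cannot be replaced by Gorenstein terminal ones. Let $\mathbb{C}^*$ act on $\mathbb{C}^5$ with weights $(1,2,-1,-1,-1)$. One quotient $Y$ has a single exceptional curve and a single singular point, of type $\frac12(1,1,1,1)$. The fourfold $X$ has embedding dimension $9$, and the flop has an exceptional plane.
\item Smoothness at the generic points of $C$ cannot be dropped. The toric threefold $\{xy=uv=w^2\}$ comes from a square of side $2$. A diagonal of the square gives a small crepant model covered by two copies of the compound Du Val hypersurface $\{z_1z_2z_3=w^2\}$.
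\item The exception in (d) is discussed at the end of section~\ref{sec:7}.
\end{enumerate}
\end{remarks}

\section{Smoothing and vanishing}\label{sec:3}

In this section $f:Y\to\Spec R$ is a curve contraction. From now on, a \emph{curve} is a nonempty closed subscheme supported in $C$, of pure dimension one and without embedded points. A curve is determined by its ideals at the generic points of $C$.

\begin{lemma}\label{lem:growth}
Let $\eta$ be a generic point of $C$, and let $P$ be the maximal ideal of $\cO_{Y,\eta}$. There is an $\epsilon>0$ such that $h^0(\cO_W)\ge\epsilon N^d$ for every $N$ and every curve $W$ whose ideal at $\eta$ lies in $P^N$.
\end{lemma}

\begin{proof}
Choose generators $y_1,\dots,y_{d-1}$ of $P$ and an element $t\in\cO_{Y,\eta}$ whose residue is transcendental over $k$. Since $f$ is birational, there is an $h\ne0$ such that $h$, $ht$ and all $hy_i$ lie in $\fm$. The initial forms of these elements in $\operatorname{gr}_P\cO_{Y,\eta}$ generate a field of transcendence degree $d$. So $d$ of the elements have algebraically independent initial forms. The monomials in these $d$ elements which have order less than $N$ are linearly independent modulo $P^N$.
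\end{proof}

\begin{lemma}\label{lem:smoothing}
The completion $\widehat Y$ of $Y$ along $C$ is the divisor of a function $\lambda$ on a formally smooth formal $k$-scheme $\cY$ of dimension $d+1$ with the same underlying space. Near the generic points of $C$ we have $\cY=\widehat Y\times\Spf k[[\lambda]]$. The bundle $\omega_\cY$ has degree zero on each component of $C$.
\end{lemma}

\begin{proof}
Only finitely many points $p_i\in C$ are singular on $Y$. Let $U_0$ be their complement. Choose an affine neighborhood $U_i\subset C$ of $p_i$, containing no other $p_j$, on which $\widehat Y$ is the divisor of a function $\lambda_i$ on a formally smooth formal scheme. Over the affine set $U_i\cap U_0$ this divisor is formally smooth, so there the ambient space is $\widehat Y\times\Spf k[[\lambda_i]]$. Glue each ambient space to $\widehat Y|_{U_0}\times\Spf k[[\lambda]]$ with $\lambda_i=\lambda$. There is no cocycle condition to check, since all overlaps lie in $U_0$. The last assertion is adjunction.
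\end{proof}

\begin{proposition}\label{prop:vanishing}
Under the hypotheses of the Main Theorem, the curve contraction over $R=\widehat{\cO}_{X,o}$ is acyclic.
\end{proposition}

\begin{proof}
We first show that $\chi(\cO_W)>0$ for every curve $W$. This number and the hypotheses are preserved by reduction modulo a general prime, so we may assume that the characteristic is positive. Let $q$ be a power of it, and let $\Fr$ be the $q$-th power map of the smoothing $\cY$. It is finite and flat of degree $q^{d+1}$.

The powers of the diagonal ideal filter $\Fr^*\Fr_*\cO_\cY$, with truncated symmetric powers of $\Omega^1_\cY$ as quotients. So its determinant is a power of $\omega_\cY$, and $\Fr_*\cO_\cY$ has degree zero on every component of $C$. The projection formula gives
\[
\chi(\Fr^*\cO_W)=q^{d+1}\chi(\cO_W).
\]
The sheaf $\Fr^*\cO_W$ has no embedded points, is killed by $\lambda^q$, and is generically free over $k[\lambda]/(\lambda^q)$. Let $K_i$ be the kernel of $\lambda^i$ on it. For $2\le i\le q$, multiplication by $\lambda$ embeds $K_i/K_{i-1}$ in $K_{i-1}/K_{i-2}$ with cokernel of finite length. The top quotient $K_q/K_{q-1}$ is the structure sheaf of a curve $W_q\subset Y$. The ideal of $W_q$ contains the Frobenius power of the ideal of $W$, and agrees with it generically. Thus
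\[
\chi(\cO_{W_q})\le q^d\chi(\cO_W).
\]
By Lemma~\ref{lem:growth}, $h^0(\cO_{W_q})\ge\epsilon q^d$. On the other hand $H^1(\cO_{W_q})$ is a quotient of $H^1(\cO_Y)\otimes R/\fm^{aq}$ for a constant $a$. Since $H^1(\cO_Y)$ is a torsion module, this has length $O(q^{d-1})$. Taking $q$ large gives $\chi(\cO_W)>0$.

Suppose that $H^1(\cO_Y)\ne0$. By the theorem on formal functions and duality, the dualizing sheaf of some curve has a nonzero section. The annihilator of this section defines a curve $W$, and we obtain an injection $\cO_W\to\omega_W$ with cokernel of finite length. Then $\chi(\cO_W)\le\chi(\omega_W)=-\chi(\cO_W)$, a contradiction.
\end{proof}

\section{Linking the fiber}\label{sec:4}

We call a curve \emph{planar} if, at each of its generic points, its ideal has the form $(y^n,z_1,\dots,z_{d-2})$ for a regular system of parameters $y,z_1,\dots,z_{d-2}$. This is no restriction on its embedding dimension at special points. The maximal ideal of a closed point will be written $\fn$.

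We use the elements of linkage \cite{PS} and the following standard fact \cite[Corollary 2.3.10]{BH}. Let $J\subset J'$ be generated by regular sequences of the same length, and let $\Delta$ be the determinant of a matrix expressing the first sequence in terms of the second. Then
\begin{equation}\label{eq:wiebe}
(J:J')=J+(\Delta),
\end{equation}
and the class of $\Delta$ modulo $J$ does not depend on the matrix.

\begin{proposition}\label{prop:link}
Let $f$ be an acyclic curve contraction whose fiber $C$ is planar. Then $R$ is a double point. Moreover, if $Y$ is regular at a closed point $p$ where $C$ has embedding dimension at least $4$, then $C$ is a complete intersection at $p$.
\end{proposition}

\begin{proof}
Take general $\xi_1,\dots,\xi_{d-1}\in\fm$, and let $D\subset Y$ be their zero scheme. The ring $\bar R=R/(\xi)$ is Cohen--Macaulay of dimension one, and $f$ is an isomorphism over its punctured spectrum. So $D$ is a Gorenstein scheme of dimension one with trivial dualizing sheaf. Let $\Gamma$ be the closure of $D\setminus C$; it is finite and birational over $\Spec\bar R$.

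Since $C$ is planar, the $\xi_i$ generate $\cI$ at the generic points of $C$. Hence $C$ and $\Gamma$ are linked in $D$, and the ideal of $\Gamma$ in $D$ is $\mathcal{H}om(\cO_C,\cO_D)\cong\omega_C$. The exact sequence $0\to\omega_C\to\cO_C\to\cO_{C\cap\Gamma}\to0$ gives
\begin{equation}\label{eq:two}
\operatorname{length}(\cO_\Gamma/\cI\cO_\Gamma)=2\chi(\cO_C)=2.
\end{equation}

We claim that $\cI\cO_\Gamma$ is principal at each $p\in C\cap\Gamma$. Let $\Sigma$ be the finite set of points of $C$ where $Y$ is singular or $C$ is not a complete intersection. Away from $\Sigma$, the spaces $\cI/\fn\cI$ form a vector bundle of rank $d-1$ on $C_{\rm red}$. Square matrices of corank at least two have codimension four, so the $\xi_i$ span a subspace of codimension at most one in each of these spaces. This proves the claim for $p\notin\Sigma$.

For $p\in\Sigma$, let $r\le d$ be the dimension of the image of $\cI$ in $\fn/\fn^2$. If $r=d$, then $C$ is smooth at $p$ and $\cI$ has $d$ minimal generators. We may take the $\xi_i$ among them, and the claim follows. If $r<d$, the $\xi_i$ span that image, so $\cI\cO_\Gamma\subset\fn^2\cO_\Gamma$. By \eqref{eq:two}, $\Gamma$ is then regular at $p$, and the claim follows again.

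The multiplicity of $\bar R$ can be computed on $\Gamma$, so by the claim and \eqref{eq:two} it equals $2$. Thus $\bar R$ is a plane double point. As $R$ is Cohen--Macaulay and the $\xi_i$ are general, $R$ is a double point.

Finally, suppose that $Y$ is regular at $p$ and that $C$ is not a complete intersection there. Then $p\in\Sigma\cap\Gamma$ and $r<d$, so $\Gamma$ is regular at $p$. Let $e=d-r$ be the embedding dimension of $C$. After a linear change, $e-1$ of the $\xi_i$ lie in $\fn^2$. Express the $\xi_i$ in terms of $d-1$ regular parameters defining $\Gamma$. The matrix has $e-1$ rows with entries in $\fn$, so \eqref{eq:wiebe} gives $\cI\cO_\Gamma\subset\fn^{e-1}\cO_\Gamma$. By \eqref{eq:two}, $e\le3$.
\end{proof}

\section{Multiple structures on a rational curve}\label{sec:5}

It remains to prove that the fiber is planar. We begin with an irreducible fiber in a regular scheme, and we describe this situation in a way that is stable under deformation.

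A \emph{neighborhood} is a noetherian formal $k$-scheme $\cY$ with reduced subscheme $Z\cong\PP^1$, whose ideal $P$ has two properties: $P/P^2$ is a vector bundle of rank $d-1$ and degree $2$, and $\operatorname{gr}_P\cO_\cY=\Sym(P/P^2)$. Over an affine open set $U\subset Z$ we then have $\cO_\cY(U)\cong k[U][[y_1,\dots,y_{d-1}]]$. Curves in $\cY$ are understood to lie in a finite thickening of $Z$. We say that $\cY$ is \emph{admissible with bound $e$} if $\chi(\cO_W)\ge1$ for every curve $W$, with equality only for curves of multiplicity at most $e$.

For a curve $W$ with ideal $J$, put
\[
V(W)=(J/PJ)/\text{torsion},
\]
a vector bundle on $Z$. A quotient $\cO_Z(a)$ of $V(W)$ defines a larger curve, with Euler characteristic $\chi(\cO_W)+a+1$. So if $\cY$ is admissible and $\chi(\cO_W)=1$, all summands of $V(W)$ have degree at least $-1$.

\begin{lemma}\label{lem:contract}
Let $W$ be a curve in a neighborhood $\cY$. Suppose that the nilradical of $\cO_W$ has a filtration with quotients $\cO_Z(-1)$, and that $V(W)$ is globally generated. Then $\cY$ is the completion of an acyclic curve contraction with $Y$ regular and with closed fiber $W$. Every admissible neighborhood contains such a curve.
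\end{lemma}

\begin{proof}
The sheaf $J/PJ$ is globally generated. The kernel of $J/J^2\to J/PJ$ is filtered by quotients of $(J/PJ)(-1)$, so it has no $H^1$. Hence $J/J^2$ is globally generated, and so is each $J^a/J^{a+1}$. These sheaves have no $H^1$, because $\cO_W$ has none. It follows that $J$ is generated by finitely many global functions, and that $H^1(\cO_{W'})=0$ for every curve $W'$.

These functions make $\cY$ proper over the formal spectrum of a power series ring, and $\cO_Z(1)$ lifts to $\cY$. By Grothendieck's existence theorem, $\cY$ is the completion of a regular scheme $Y$, projective over the complete normal local domain $R=H^0(\cO_\cY)$. Since $H^0(\cO_W)=k$, the closed fiber is $W$.

The dimension of $R$ is $d$ or $d-1$. In the second case a system of parameters would cut out a curve $W'$ whose dualizing sheaf has degree zero. Then $\chi(\cO_{W'})=0$, which is impossible. So $\dim R=d$ and $Y\to\Spec R$ is birational.

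For the last assertion, start with $Z$ and enlarge it by quotients $\cO_Z(-1)$ of $V$ for as long as possible. Admissibility forces the process to stop, and it stops only when $V$ is globally generated.
\end{proof}

Let $W=W_n$ be planar, with generic ideal $(y^n,z_1,\dots,z_{d-2})$. For $i\le n$, let $W_i$ be the curve with generic ideal $(y^i,z_1,\dots,z_{d-2})$; this is the filtration of B\u anic\u a and Forster \cite{BF}. Write $J_i$ for its ideal, with $J_0=\cO_\cY$, and put $V_i=V(W_i)$. The quotients $L_i=J_i/J_{i+1}$ are line bundles on $Z$. For $i\ge2$, the map $V_i\to P/P^2$ has an image $B_i$ of rank $d-2$, and we get
\begin{equation}\label{eq:AB}
0\to A_i\to V_i\to B_i\to0 .
\end{equation}
The line bundle $A_i$ is the image of $J_i\cap P^2$. Both $L_i$ and $A_i$ are generically spanned by $y^i$, so we can define integers by
\[
L_i=L_1^{i}\Big(\sum_p\delta_i(p)\,p\Big),\qquad
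A_i=L_1^{i}\Big(\sum_p\alpha_i(p)\,p\Big).
\]
Let $\tau_i(p)$ be the length of $B_2/B_i$ at $p$. For $i,j\ge1$, multiplication maps $L_i\otimes L_j$ into $A_{i+j}$, which lies in $L_{i+j}$ when the latter is defined. The embedding dimension of $W_i$ at $p$ is
\begin{equation}\label{eq:embdim}
2+\dim\,(B_2/B_i)\otimes k(p).
\end{equation}
All of this makes sense for germs of curves at $p$. The letter $t$ will denote a local parameter of $Z$ at the point under discussion.

\begin{lemma}\label{lem:adj}
Let $n\ge2$, and suppose that $W_n$ is a complete intersection at $p$. Then $J_n=(h,z_1,\dots,z_{d-2})$ near $p$, where $h\in P^2$ generates $A_n$ and the $z_j\in J_n$ are any lifts of a basis of $B_n$. Moreover
\[
\alpha_n(p)=\delta_{n-1}(p)+\tau_n(p).
\]
\end{lemma}

\begin{proof}
The sheaf $J_n/PJ_n$ is free at $p$, which gives the first statement. We have $(J_n:P)=J_{n-1}$. By \eqref{eq:wiebe}, $L_{n-1}$ is generated by the determinant of $(h,z)$ with respect to generators of $P$ at $p$. Let $y$ generate $L_1$ at $p$. Generically $h\equiv cy^n$ modulo $(z)$, where $c|_Z$ has order $-\alpha_n(p)$. The determinant with respect to $(y,z)$ is $cy^{n-1}$. Passing from $(y,z)$ to generators of $P$ at $p$ multiplies it by a function of order $\tau_n(p)$.
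\end{proof}

Call a planar curve $W_n$ \emph{good} if $L_i\cong\cO_Z(-1)$ for $0<i<n$ and, when $n\ge2$, the bundle $B_n$ is globally generated. Then $\chi(\cO_{W_n})=1$. The $W_i$ are good as well, since a bundle on $\PP^1$ which is generically generated by global sections is globally generated.

For a good curve, the map $L_1\otimes L_{i-1}\to A_i$ gives $\deg A_i\ge-2$. So for $2\le i<n$ there are two possibilities. Either $A_i=L_i$, or $A_i\cong\cO_Z(-2)$ and $L_i=A_i(p)$ for one point $p$. In the second case we say that \emph{step $i$ has a pole at $p$}. The kernel of $V_i\to L_i$ maps isomorphically onto $B_{i+1}$, so $B_i/B_{i+1}\cong L_i/A_i$. Thus $\tau_n(p)$ counts the poles at $p$. Since $\deg B_2=3$,
\begin{equation}\label{eq:budget}
\deg B_n=3-\text{(number of poles)}.
\end{equation}
In particular, a good curve has at most three poles.

\begin{lemma}\label{lem:gor}
Let $W_n$ be good, with $n\ge2$ and $A_n\cong\cO_Z(-2)$. Let $\rho:V_n\to A_n$ be a retraction defined near $p$, and let $E_\rho$ be the germ defined by the kernel of the resulting map $J_n\to A_n$. Then $E_\rho$ is planar of multiplicity $n+1$, with $L_n=A_n$ and $B_{n+1}=B_n$. If $W_n$ has embedding dimension at most $3$ at $p$, then $E_\rho$ is a complete intersection.
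\end{lemma}

\begin{proof}
The first assertion follows from the definitions. For $0<i<n$, the product $L_i\otimes L_{n-i}\to A_n$ is a nonzero map between line bundles of degree $-2$, hence an isomorphism. Choose a basis $e_0,\dots,e_n$ of $\widehat{\cO}_{E_\rho,p}$ over $k[[t]]$ with $e_i$ generating $L_i$. The coefficient of $e_n$ in $e_ie_j$ is zero for $i+j>n$ and a unit for $i+j=n$. So this coefficient defines a perfect pairing, and $E_\rho$ is Gorenstein. By \eqref{eq:embdim} it has the same embedding dimension as $W_n$. A Gorenstein ring of embedding codimension at most two is a complete intersection.
\end{proof}

\begin{lemma}\label{lem:poles}
Let $W_n$ be good.
\begin{enumerate}
\item[(i)] The bundles $A_2$ and $A_3$ have degree $-2$ whenever they are defined. If $W_4$ is defined and has a point of embedding dimension $4$, then $\deg A_4=-2$.
\item[(ii)] Suppose that $W_n$ has embedding dimension at least $4$ at a point $s$, and let $m$ be the least index for which $W_m$ does. Then all poles occur in steps $i\le m$, and $V_n$ is not globally generated.
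\end{enumerate}
\end{lemma}

\begin{proof}
(i) At a point with no pole the curve lies on a smooth surface, so all $\delta_i$ and $\alpha_i$ vanish there. Hence $A_2=L_1^2$.

At the pole of step $2$, choose generators $y,u,w_1,\dots,w_{d-3}$ of $P$ with $J_2=(y^2,u,w)$, such that $V_2\to L_2$ kills $tu-y^2$ and the $w_j$. Then
\[
J_3=(tu-y^2,\ yu,\ u^2,\ w).
\]
Since $tu^2\in PJ_3$, the elements $tu-y^2$, $yu$, $w_j$ form a basis of $V_3$, and the kernel of $J_3\to V_3$ is $PJ_3+(u^2)$. So $A_3$ is generated by $yu=y^3/t$, and $\deg A_3=-2$.

Suppose that $W_4$ has embedding dimension $4$, necessarily at this point. The map $V_3\to L_3$ vanishes there on $yu$. It also vanishes there on $tu-y^2$: otherwise each $w_j$ could be moved into $J_4$ by adding an element of $\fn^2$. So some $w_j$, call it $v$, generates $L_3$. Rescale $v$, and subtract multiples of $v$ from $u$ and from the other $w_j$. We can thus arrange that $J_4$ contains $tu-y^2$, $tv-yu$ and the other $w_j$.

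Now $J_4\cap P^2=PJ_3+(u^2)$. Its image in $A_4$ is found by setting $u=y^2/t$, $v=y^3/t^2$ and the other $w_j$ to zero, and taking the coefficient of $y^4$. The image is generated by $y^4/t^2$, so $\deg A_4=-2$.

(ii) By \eqref{eq:embdim}, $m\ge4$ and step $m-1$ has a pole at $s$. If $m>4$, the three poles occur in steps $2$, $3$ and $m-1$. If $m=4$, the poles occur in steps $2$, $3$ and (when $n>4$) $4$. This proves the first assertion. It also shows that at most one pole lies away from $s$, and that it occurs in a step $j\le4$.

Suppose that $V_n$ is globally generated. By Lemma~\ref{lem:contract} and Proposition~\ref{prop:link}, $W_n$ is a complete intersection at $s$. Its embedding codimension there is at least $3$, so $n\ge8$. It is not a complete intersection everywhere, for otherwise its dualizing sheaf would be a line bundle, of degree $-2$ and yet of degree divisible by $n$. So there is a pole at a point $p\ne s$, in a step $j\le4$. We show that the product
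\begin{equation}\label{eq:product}
L_j\otimes L_{n-1-j}\to L_{n-1}
\end{equation}
is onto. This is absurd, since the two sides have degrees $-2$ and $-1$.

Away from $s$ and $p$ all $\delta_i$ vanish. At $s$ the curve is Gorenstein, and $J_{n-i}/J_n$ is the annihilator of $J_i/J_n$. So the duality pairing makes \eqref{eq:product} an isomorphism there. At $p$ the curve $W_j$ is a complete intersection and $B_n=B_{j+1}$. Hence $J_j=J_n+(u)$, where $u$ generates $L_j$. It follows that $J_{n-1}=J_n+uJ_{n-1-j}$, so \eqref{eq:product} is onto at $p$.
\end{proof}

Now let $\cY$ be admissible and let $W_n$ be good. If $V_n$ has no summand $\cO_Z(-1)$, it is globally generated. Suppose that it has exactly one. The projection $V_n\to\cO_Z(-1)$ is nonzero on $A_n$ (for $n\ge2$), because $B_n$ is globally generated. So it defines a planar curve $W_{n+1}$, which is good since $B_{n+1}$ is the kernel of the projection. In the remaining case $V_n$ has at least two summands $\cO_Z(-1)$, and we say that $W_n$ \emph{forks}. Our goal is to show that this never happens.

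If $W_n$ forks and $n\ge2$, then $\Hom(V_n,\cO_Z(-1))$ embeds in $\Hom(A_n,\cO_Z(-1))$. Hence
\begin{equation}\label{eq:fork}
A_n\cong\cO_Z(-2),\qquad V_n=\cO_Z(-1)^2\oplus V',
\end{equation}
and $A_n\oplus V'$ is a subbundle of $V_n$ with quotient $\cO_Z$.

\begin{proposition}\label{prop:volume}
Let $\cY$ be admissible.
\begin{enumerate}
\item[(i)] The curve $W_1=Z$ does not fork.
\item[(ii)] Let $W_n$ be good, with $n\ge2$ and $A_n\cong\cO_Z(-2)$. Let $A_n\oplus V'$ be a subbundle of $V_n$ whose quotient $Q$ has degree zero. Then there is a point at which $E_\rho$ is not a complete intersection for any retraction $\rho$ killing $V'$.
\end{enumerate}
\end{proposition}

\begin{proof}
In each case we assume the contrary, and construct ideals $\cO_\cY=\fa_0\supset\fa_1\supset\cdots$ of curves by giving positive weights to generic generators of $P$. The quotients $G_N=\fa_N/\fa_{N+1}$ are vector bundles on $Z$ of rank $O(N^{d-2})$, and we will show that $\deg G_N\le0$. Then $\chi(\cO_\cY/\fa_N)\le O(N^{d-1})$. But by Lemmas~\ref{lem:contract} and~\ref{lem:growth} this number is at least a positive multiple of $N^d$, a contradiction.

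(i) Write $P/P^2=\cO_Z(-1)^2\oplus V'$, so that $\deg V'=4$. Give weight $1$ to $P$ and weight $2$ to the inverse image of $V'$. Then $G_N$ is filtered by the bundles $\Sym^i(\cO_Z(-1)^2)\otimes\Sym^jV'$ with $i+2j=N$. Therefore
\[
\sum_N(\deg G_N)\,q^N=\frac{\frac{-2q}{1-q}+\frac{4q^2}{1-q^2}}{(1-q)^2(1-q^2)^{d-3}}
=\frac{-2q}{(1-q)(1-q^2)^{d-2}},
\]
which has no positive coefficient.

(ii) Give weight $1$ to $P$, weight $n$ to $J_n$, and weight $n+1$ to the inverse image of $V'$ in $J_n$. Concretely, choose generic coordinates $y,z,w$, where the $z$ and $w$ lie in $J_n$ and lift bases of $Q$ and $V'$. They have weights $1$, $n$ and $n+1$. Put
\[
H=L_1^{n+1}\Big(\sum_p\big(\alpha_n(p)+\tau_n(p)\big)\,p\Big).
\]
Since $\sum\alpha_n(p)=n-2$, equation \eqref{eq:budget} gives $\deg H=-\deg B_n=-\deg V'$. Put $L_n=A_n$ and
\[
G^0_N=\bigoplus_{\substack{i+nj+(n+1)r=N\\ 0\le i\le n}}L_i\otimes\Sym^jQ\otimes\Sym^r(H\oplus V').
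\]
The bundles $Q$ and $H\oplus V'$ have degree zero and $\deg L_i\le0$, so $\deg G_N^0\le0$. It suffices to show that $\det G_N\cong\det G^0_N$.

The monomials in $y,z,w$ identify the generic fibers of $G_N$ and $G_N^0$. Choosing other lifts adds multiples of $y^n$ to the initial forms of the $z$, and multiples of $y^{n+1}$ and $yz$ to those of the $w$. This changes the identification by a unipotent map. So the generic fibers of the two determinants are identified canonically.

Fix $p\in Z$ and a retraction $\rho$ killing $V'$ for which $E=E_\rho$ is a complete intersection at $p$. By Lemma~\ref{lem:adj}, its ideal is $(h,z,w)$, where $w$ lifts a basis of $V'$ at $p$, $z$ lifts a basis of $\ker\rho/V'\cong Q$, and $h\in P^2$. The same lemma gives $\alpha_{n+1}(p)=\alpha_n(p)+\tau_n(p)$ for $E$. So $h$ has weight $n+1$, and its initial form modulo the $z$ is a generator of $H$ at $p$.

Let $e_i\in J_i$ generate $L_i$ at $p$, for $0\le i\le n$. Since $(h,z,w)$ is a regular sequence, the monomials $e_ih^az^\beta w^\gamma$ form a topological basis of $\widehat{\cO}_{\cY,p}$ over $k[[t]]$. The initial forms of those of weight $N$ agree with a basis of $G^0_N$ at $p$, up to terms of higher degree in $z$. In particular they are linearly independent. Hence $\fa_N$ is spanned at $p$ by the monomials of weight at least $N$, and those of weight $N$ form a basis of $G_N$. The two bases differ by a unipotent matrix, so the determinants agree at $p$.
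\end{proof}

By \eqref{eq:fork} and Lemma~\ref{lem:gor}, the proposition shows that a good curve which forks must have a point of embedding dimension at least $4$.

\section{Deformations}\label{sec:6}

We will exclude points of embedding dimension at least $4$ by deforming the neighborhood. We first describe the deformations to be used.

Let $\cY$ be admissible with bound $e$. Let $U$ be an affine neighborhood of a point $s\in Z$, and put $U^*=U\setminus\{s\}$. Suppose that
\[
\cO_\cY(U^*)=k[U^*][[y,g_1,\dots,g_{d-2}]],
\]
and let $g_j(\lambda)\in P(U^*)[\lambda]$ satisfy $g_j(0)=g_j$. The substitution $y\mapsto y$, $g_j\mapsto g_j(\lambda)$ is a $k[U^*][[\lambda]]$-automorphism $\theta$ of $\cO_\cY(U^*)[[\lambda]]$. Glue the trivial deformations of $\cY$ over $Z\setminus\{s\}$ and over $U$, identifying a function on the first with its image under $\theta$ on the second.

Modulo any power of $P$, the result is a flat proper formal scheme of relative dimension one over $k[[\lambda]]$. It is therefore algebraizable, together with its closed subschemes. Extend scalars to an algebraic closure $K$ of $k((\lambda))$, and take the limit over the powers of $P$. We obtain a neighborhood $\cY'$ over $K$. Its complete local ring at $s$ is obtained from that of $\cY$ by extension of scalars.

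\emph{The neighborhood $\cY'$ is admissible with the same bound $e$.} Indeed, a curve in $\cY'$ is defined over a finite extension of $k((\lambda))$. Its flat limit is a subscheme of $\cY$ with the same multiplicity and Euler characteristic, and removing embedded points can only lower the latter.

\begin{proposition}\label{prop:embdim}
A good curve in an admissible neighborhood has embedding dimension at most $3$ everywhere.
\end{proposition}

\begin{proof}
Suppose not. Fix $d$ and $e$, and consider all counterexamples $(\cY,W_n,s)$ with bound $e$, over all algebraically closed fields. Since $n\le e$, some have $n$ maximal; call these \emph{extremal}. By Lemma~\ref{lem:poles}(ii) and maximality, an extremal curve forks. In particular $A_n\cong\cO_Z(-2)$. At least two poles lie at $s$, so $\deg B_n\le1$, and the embedding dimension is at most $3$ away from $s$.

Let $g_1,\dots,g_{d-2}\in J_n$ lift a basis of $B_n$ at $s$, and let $y$ generate $L_1$ at $s$. We take $U$ so small that $y,g$ are coordinates over $U^*$, and that all local choices below are valid on $U$.

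\medskip\noindent
\emph{Step 1. For an extremal curve, $B_n$ is trivial.}

Otherwise $B_n$ has a summand $\cO_Z(1)$. The sequence
\[
0\to\cO_Z(-2)\to\cO_Z(-1)\oplus\cO_Z\to\cO_Z(1)\to0
\]
gives a class $\gamma\in\Ext^1(B_n,A_n)$ whose middle term has only one summand $\cO_Z(-1)$. Represent $\gamma$ by a \v Cech cocycle $g_j\mapsto c_jy^n$ on $U^*$, and deform with $g_j(\lambda)=g_j+\lambda c_jy^n$.

Here $\theta$ is the identity modulo $J_n\cap P^2$. So $W_n\otimes K$ is a good curve in $\cY'$, and it is extremal. The class of \eqref{eq:AB} has changed from some $\gamma_0$ to $\gamma_0\pm\lambda\gamma$. Up to a scalar, this is the generic point of a line through $\gamma$ (or $\gamma$ itself). By semicontinuity the new curve does not fork, a contradiction.

\medskip\noindent
\emph{Step 2. A family of surface germs at $s$.}

Let $m$ be as in Lemma~\ref{lem:poles}(ii), and let $T\subset P^2$ be the kernel of $J_{m-1}\to V_{m-1}$. Step $m-1$ has its pole at $s$. So there are elements $a,u,z_2,\dots,z_{d-2}$ lifting a basis of $V_{m-1}$ at $s$, with $a\in P^2$ generating $A_{m-1}$, such that
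\[
J_m=T+(tu-a,z_2,\dots,z_{d-2}).
\]
By Lemma~\ref{lem:gor}, the germ $E$ with ideal $T+(u,z_2,\dots,z_{d-2})$ is a complete intersection. By Lemma~\ref{lem:adj}, this ideal equals $(h,u,z_2,\dots,z_{d-2})$ with $h\in P^2$, and then $h\in T$.

Write $g_j=c_j(tu-a)+r_j$ with $c_j\in k[U]$ and $r_j\in T+(z_2,\dots,z_{d-2})$. Put $z_1(\lambda)=tu-(1-\lambda)a$, and define
\begin{equation}\label{eq:family}
\begin{aligned}
g_1(\lambda)&=(1-\lambda)\big(c_1z_1(\lambda)+r_1\big)+\lambda\big(z_1(\lambda)+h\big),\\
g_j(\lambda)&=(1-\lambda)\big(c_jz_1(\lambda)+r_j\big)+\lambda z_j\qquad(j\ge2).
\end{aligned}
\end{equation}
Then $g_j(0)=g_j$, and every $g_j(\lambda)$ lies in
\[
J(\lambda)=T+(z_1(\lambda),z_2,\dots,z_{d-2}).
\]
In $P/P^2$, the $g_j(\lambda)$ are obtained from the basis $tu,z_2,\dots,z_{d-2}$ of $B_m$ by a matrix which is the identity at $\lambda=1$. So they form a basis of $B_m$ at $s$, both for $\lambda=1$ and over $K$.

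Consider the surface $S_1$ defined by $g(1)=(tu+h,z_2,\dots,z_{d-2})$. It is generically smooth along $Z$, so it contains one planar germ of each multiplicity. Let $\bar\delta_i$ be the invariants $\delta_i(s)$ of these germs. The germ of multiplicity $m$ is $E$, and it is the divisor $u=0$ on $S_1$. Hence
\begin{equation}\label{eq:periodic}
\bar\delta_{i+m}=\bar\delta_i+\bar\delta_m ,
\end{equation}
and the germs of multiplicity divisible by $m$ are complete intersections. On $S_1$ we have $u=-h/t$, so Lemma~\ref{lem:adj} for $E$ gives $\bar\delta_m=\bar\delta_{m-1}+\tau_{m-1}(s)+1$. In terms of the invariants of $W_m$,
\begin{equation}\label{eq:bar}
\begin{gathered}
\bar\delta_i=\delta_i(s)\quad(i\le m-2),\qquad \bar\delta_{m-1}=\delta_{m-1}(s)-1,\\
\bar\delta_m=\delta_{m-1}(s)+\tau_m(s)-1 .
\end{gathered}
\end{equation}

\medskip\noindent
\emph{Step 3. Deforming by \eqref{eq:family} gives another extremal curve.}

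Glue the constant family $W_i$ over $Z\setminus\{s\}$ to the subscheme over $U$ with ideal $(g(\lambda))+P^i$. Let $W_i'\subset\cY'$ be the generic fiber with its embedded points removed. These are planar curves, and we use primes for their invariants.

The $g_j(\lambda)$ over $U$, and $B_n$ away from $s$, glue to a deformation of the trivial bundle $B_n$. This deformation is again trivial, and its generic fiber lies in $B_i'$. So $B'_i$ is globally generated for $2\le i\le n$.

For $i<m$, the ideal $J_i[[\lambda]]$ over $U$ defines a flat deformation of $W_i$. For $i=m$, the ideal $J(\lambda)$ does. Each of these ideals contains $(y^i,g(\lambda))$, and so equals it over $U^*$ by Nakayama's lemma. We thus get flat deformations of $W_i$ for $i\le m$. Their generic fibers have $\chi=1$, so by admissibility they have no embedded points and are the $W_i'$. Hence $W_m'$ is good. From the form of $J(\lambda)$, it has embedding dimension $4$ at $s$, and it has the same $\delta_i(s)$ for $i<m$ and the same $\tau_m(s)$ as $W_m$.

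Suppose that $W_i'$ is good, with $m\le i<n$. In the sequence
\[
0\to B'_{i+1}\to V'_i\to L'_i\to0
\]
we have $\deg L'_i\ge-1$ by admissibility. If $\deg L_i'\ge0$, then $V_i'$ would be globally generated, contrary to Lemma~\ref{lem:poles}(ii). So $W'_{i+1}$ is good. By induction $W_n'$ is good, and hence extremal.

We now work on $\cY'$ and drop the primes. Thus $A_n\cong\cO_Z(-2)$, and by Step 1 the bundle $B_n$ is trivial and there are three poles. Since the $g_j(\lambda)$ span $B_m$ at $s$, no step $i\ge m$ has a pole at $s$. Let $\rho:V_n\to A_n$ be the retraction at $s$ which kills the $g_j(\lambda)$. Then $E_\rho$ is the germ of multiplicity $n+1$ on the surface $g(\lambda)=0$.

\medskip\noindent
\emph{Step 4. The germ $E_\rho$ is a complete intersection.}

Put $L_n=A_n$ and $\delta_n=\alpha_n$. For $0\le i\le n$, let
\[
\kappa_i=-i+\bar\delta_i+\sum_{p\ne s}\delta_i(p)=\deg L_i+\bar\delta_i-\delta_i(s).
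\]
By \eqref{eq:bar} we have $\kappa_0=0$, $\kappa_i=-1$ for $0<i<m-1$, and $\kappa_{m-1}=-2$.

At a point $p\ne s$ we have $L_{m-1}=A_{m-1}$, so $W_m$ is a complete intersection there by Lemma~\ref{lem:gor}. By Lemma~\ref{lem:adj}, $\delta_m(p)-\delta_{m-1}(p)$ is the number of poles at $p$ in steps $i\le m$. All three poles occur in such steps, and $\sum_p\delta_{m-1}(p)=m-2$. Together with \eqref{eq:bar}, this gives
\[
\kappa_m=-m+(m-2)+3-1=0 .
\]
The $\delta_i(p)$ are superadditive in $i$, so \eqref{eq:periodic} gives $\kappa_{i+m}\ge\kappa_i$. The first $m$ values of $\kappa_i+1$ are $1,0,\dots,0,-1$. Since $\sum_{i=0}^n(\deg L_i+1)=0$, we obtain
\begin{equation}\label{eq:lower}
\sum_{i=0}^n\big(\bar\delta_i-\delta_i(s)\big)=\sum_{i=0}^n(\kappa_i+1)\ge0,
\end{equation}
with equality only if $m$ divides $n+1$.

Specializing to $\lambda=1$ gives the opposite inequality. Let $\mathcal{R}$ be the local ring of $U\times\mathbb{A}^1_\lambda$ at $(s,1)$. Let $\mathcal{A}$ be the finite $\mathcal{R}$-algebra defined by the ideal $(g(\lambda))+P^{n+1}$, taken modulo its $t$-torsion. Then $\mathcal{A}[1/t]=\mathcal{R}[1/t][y]/(y^{n+1})$. So $\mathcal{A}$ is flat over $k[\lambda]$, and $\bigoplus_{i\le n}\mathcal{R}y^i\to\mathcal{A}$ remains injective modulo $\lambda-1$. Its cokernel is therefore finite and flat over $k[\lambda]_{(\lambda-1)}$. The generic rank of this cokernel is $\sum\delta_i(s)$. The length of its special fiber is $\sum\bar\delta_i$ plus the length of the $t$-torsion of $\mathcal{A}/(\lambda-1)$.

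Comparing with \eqref{eq:lower}, we find that this torsion vanishes and that $m$ divides $n+1$. So $\mathcal{A}/(\lambda-1)$ is the local ring of the germ of multiplicity $n+1$ on $S_1$, which is a complete intersection. By flatness $\mathcal{A}$ is a complete intersection, and so is its generic fiber $E_\rho$.

\medskip
At every point other than $s$, any retraction gives a complete intersection, by Lemma~\ref{lem:gor}. Since $\deg B_n=0$, this contradicts Proposition~\ref{prop:volume}(ii) with $V'=0$.
\end{proof}

By Propositions~\ref{prop:volume} and~\ref{prop:embdim}, no good curve in an admissible neighborhood forks. Starting from $Z$ and enlarging it for as long as possible, we obtain the following.

\begin{theorem}\label{thm:planar}
Every admissible neighborhood contains a good curve $W_n$ with $V_n$ globally generated.\qed
\end{theorem}

\section{The general case}\label{sec:7}

We now allow $Y$ to be singular and $C$ to be reducible.

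\begin{theorem}\label{thm:double}
For every acyclic curve contraction, $C$ is planar and $R$ is a double point.
\end{theorem}

\begin{proof}
By Proposition~\ref{prop:link} it suffices to prove that $C$ is planar. We use induction on the number of components.

Let $C$ be irreducible. The smoothing $\cY$ of Lemma~\ref{lem:smoothing} is a neighborhood of dimension $d+1$. For a curve $W\subset\cY$, the powers of $\lambda$ filter $\cO_W$ by quotients of $\cO_{\widehat Y}$. So $H^1(\cO_W)=0$ and $\chi(\cO_W)\ge1$. Since $H^1(\cO_Y)=0$, the elements of $\fm$ lift to $\cY$, and with $\lambda$ they generate the ideal of $C$. If $\chi(\cO_W)=1$, these functions vanish on $W$, so $W\subset C$. Thus $\cY$ is admissible, and the curve $W_n$ of Theorem~\ref{thm:planar} lies in $C$. By Lemma~\ref{lem:contract} its ideal is generated by global functions. These vanish on $C$ because $H^0(\cO_C)=k$. So $C=W_n$ has embedding dimension at most two at its general points, and it is planar in $Y$.

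Let $C$ be reducible, and fix a component $Z$. The line bundle of degree one on $Z$ and zero on the other components is globally generated. It defines a factorization $Y\to Y'\to\Spec R$, with $Y'$ normal, in which the first map contracts exactly the other components of $C$. Over the completion of $Y'$ at a closed point with one-dimensional fiber, $Y\to Y'$ is an acyclic curve contraction with fewer components. By induction these points are double points of $Y'$. Near all other closed points, $Y\to Y'$ is an isomorphism.

So $Y'$ has hypersurface singularities and is regular at the generic point of its closed fiber. We have $\omega_{Y'}\cong\cO_{Y'}$ and $H^1(\cO_{Y'})=0$, because the same holds on $Y$. The irreducible case applies to $Y'$, and shows that $C$ is planar along $Z$.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
Part (a) follows from Proposition~\ref{prop:vanishing} and Theorem~\ref{thm:double}. Part (b) follows from Theorem~\ref{thm:mf}. The existence of the flop near $o$ amounts to the finite generation of $\bigoplus_n f_*L^{-n}$ at $o$, which can be checked after completion.

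For (c), take a divisor centered at $o$. Its center on $Y$ is either a component of $C$, along which $Y$ is generically smooth, or a closed point. In both cases its log discrepancy is at least $d-1$; at a singular point this uses the theorem of Ishii and Reguera. Since $f$ is crepant and $X$ is a normal hypersurface at $o$, the same theorem shows that $X$ is compound Du Val.

Let $S_0\subset\Spec R$ be the general surface section, and let $S=f^{-1}(S_0)$. The map $S\to S_0$ is an isomorphism away from $C$. So $S$ is a complete intersection surface in $Y$, with trivial dualizing sheaf. It is regular at the generic points of $C$, because $C$ is planar. Hence $S$ is normal and crepant over $S_0$, and the minimal resolution dominates it. On the minimal resolution $\fm$ cuts out the fundamental cycle \cite{Artin}, which is the highest root. This proves (c).

For (d), the completion of $Y$ is an admissible neighborhood, and $C=W_\ell$ is good as in the proof of Theorem~\ref{thm:double}. The cases $\ell=5,6$ follow from (c). The equations $\xi_1,\dots,\xi_{d-2}$ of $S$ give general sections of $V_\ell$, since $\fm\to H^0(V_\ell)$ is onto by the proof of Lemma~\ref{lem:contract}. They are therefore independent at every point of $Z$. If $\ell=1$, then $S$ is smooth and $S_0$ has type $A_1$.

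Let $\ell$ be $2$, $3$ or $4$. By Lemma~\ref{lem:poles}(i) and \eqref{eq:budget}, $\deg B_\ell=5-\ell$. So the images of the $\xi_j$ in $B_\ell$ become dependent along a divisor $D$ of degree $5-\ell$, and $D$ avoids the poles. We claim that $D$ is reduced. For $\ell=4$ this is clear.

For $\ell=3$ the bundle $V_3$ is trivial, and $A_3\to V_3$ is given by quadratic forms with no common zero. Then $D$ is a general member of the linear system they span, which is reduced outside characteristic $2$.

For $\ell=2$ we have $V_2=\cO_Z(1)\oplus\cO_Z^{d-2}$, and $A_2\to V_2$ is given by a cubic form and quadratic forms with no common zero. Then $D$ is a general member of the system spanned by the cubic and the linear multiples of the quadrics. This system has degree $3$, dimension at least $2$, and no base points. It maps $Z$ birationally onto its image, so $D$ is reduced.

At a point of $D$, the curve $C$ is a complete intersection of embedding dimension two. After a linear change, $\xi_2,\dots,\xi_{d-2}$ are part of a coordinate system. Modulo these, $\cI=(y^\ell,u)$ in suitable coordinates $t,y,u$, and $\xi_1=cy^\ell+uv$ with $c$ a unit and $v|_Z$ vanishing simply. So $S$ has an $A_{\ell-1}$ singularity there.

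Thus the Dynkin diagram of $S_0$ has a vertex with coefficient $\ell$ whose complement has at least $5-\ell$ components of type $A_{\ell-1}$. For $\ell=2,3,4$ the only such diagrams are $D_4$, $E_6$ and $E_7$, respectively.
\end{proof}

The exception in (d) does occur, at least for curve contractions over a complete local ring. Let $k$ have characteristic $2$, and start with a neighborhood having $P/P^2=\cO_Z(-1)\oplus\cO_Z(3)$. The regluing $g\mapsto g+cy^n$ of Step 1, performed with $\lambda=1$, realizes any class in $\Ext^1(B_n,A_n)$ without changing $W_n$. First arrange that $V_2\cong\cO_Z(-1)\oplus\cO_Z(2)$, which gives a good curve $W_3$. Then arrange that $V_3\cong\cO_Z^2$ maps onto $B_3=\cO_Z(2)$ by the sections $1$ and $t^2$.

By Lemma~\ref{lem:contract} we obtain a curve contraction of length $3$ of a regular threefold. Every section of $B_3$ coming from $\fm$ is a square. So the general surface $S$ has exactly two singular points, namely the pole and one double zero. A section of type $E_6$ would give three.

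\end{document}
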